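\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bD}{\mathbf{D}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\title{On 2-characters of graphs and homomorphism counts from surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper is about pairs of graphs which receive the same number of homomorphisms from every graph embeddable in a given closed surface. For the sphere, Man\v{c}inska and Roberson proved that this relation is quantum isomorphism. We describe it for all other surfaces, by carrying Bartlett's functorial 2-character over from finite groups to quantum isomorphisms.

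The first result is that the 2-character of graphs is a fully faithful functor which records exactly the toroidal counts. Thus two graphs have the same toroidal counts if and only if their quantum isomorphism algebra has an invertible trace.

The second result gives two algebraic criteria for an arbitrary closed surface, orientable or not. When the quantum automorphism group is finite, they reduce to an identity between the dimensions and indicators of the irreducible quantum isomorphisms.

The last result is that Roberson's conjecture on homomorphism distinguishing closed classes holds for the torus and the projective plane. For other surfaces we prove it for graphs of maximum degree three, which is enough to decide how the relations of any two surfaces compare.
\end{abstract}

\section{Introduction}

There are three main results in this paper. Two of them say when a pair of graphs cannot be told apart by counting homomorphisms from the graphs on a surface. The third asks which other counts are then forced to agree.

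\subsection{Background}

\subsubsection*{Counting homomorphisms}
Graphs are finite and simple, and $X,Y$ always denote nonempty graphs. Lov\'asz \cite{Lo} proved that the numbers $\hom(F,X)$, as $F$ runs over all graphs, determine $X$ up to isomorphism. For a closed connected surface $\Sigma$, we write
\[
X\equiv_\Sigma Y
\]
if $\hom(F,X)=\hom(F,Y)$ for every $F$ which embeds in $\Sigma$. We write $\Sigma_{a,b}$ for the sphere with $a$ handles and $b$ cross-caps.

\subsubsection*{The planar theorem}
The \emph{quantum isomorphism algebra} $\cO(X,Y)$ is the unital complex algebra with generators $u_{yx}$, for $y\in V(Y)$ and $x\in V(X)$, and relations
\begin{equation}\label{rel}
\begin{gathered}
u_{yx}u_{yx'}=\delta_{xx'}u_{yx},\qquad u_{yx}u_{y'x}=\delta_{yy'}u_{yx},\\
\sum_x u_{yx}=1,\qquad \sum_y u_{yx}=1,\qquad uA_X=A_Yu .
\end{gathered}
\end{equation}
Here $A_X$ and $A_Y$ are the adjacency matrices. The one-dimensional representations of $\cO(X,Y)$ are the isomorphisms $X\to Y$. The graphs are \emph{quantum isomorphic} \cite{AMR} exactly when $\cO(X,Y)\neq0$ \cite{BCE}. Man\v{c}inska and Roberson \cite{MR} proved that this is the relation $\equiv_\Sigma$ for the sphere.

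\subsubsection*{Two problems about surfaces}
The first problem is to find the counterpart of this theorem for the other surfaces. Neuen and Seppelt \cite{NS} recently showed that raising the Euler genus always gives a strictly finer relation. They point out that they had to work without any characterization of these relations.

The second problem is due to Roberson \cite{Ro}. A class of graphs is \emph{homomorphism distinguishing closed} if, for each graph $G$ outside it, some pair of graphs has equal counts from the class but different counts from $G$. Roberson conjectured that this holds for every class closed under minors and disjoint unions, and proved it for planar graphs. The general conjecture is now known to be false \cite{Kr}. The case of surfaces is left open in \cite{NS}.

We solve the first problem for all surfaces, and the second for the torus and the projective plane.

\subsubsection*{The 2-character}
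Our starting point is Bartlett's thesis \cite{Ba}. A 2-representation of a finite group has a \emph{2-character} \cite{Ba,GK}, which lives in the category attached to the circle. Bartlett also assigned a character to each \emph{morphism} of 2-representations, by closing it into a loop, and proved that the resulting functor is fully faithful after complexification. He showed too that inequivalent 2-representations can share a 2-character.

So having the same 2-character is weaker than being equivalent, and full faithfulness says what it amounts to: some \emph{linear combination} of morphisms is invertible. We let graphs play the part of 2-representations, and quantum isomorphisms the part of morphisms. The weaker relation then has a combinatorial meaning.

\begin{center}
\fbox{The toroidal homomorphism counts of a graph are its 2-character.}
\end{center}

\subsection{The torus and the projective plane}

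For words $\by=y_1\cdots y_n$ and $\bx=x_1\cdots x_n$ of vertices, put $u_{\by\bx}=u_{y_1x_1}\cdots u_{y_nx_n}$. Let $u^{[n]}$ be the matrix with these entries. The relations \eqref{rel} are preserved when products are read backwards. Hence $\cO(X,Y)$ has a linear anti-automorphism $c\mapsto c^t$ and an antilinear one $c\mapsto c^*$, both fixing the generators.

A linear functional $\phi$ on $\cO(X,Y)$ is a \emph{trace} if $\phi(cc')=\phi(c'c)$, and is \emph{symmetric} if $\phi(c^t)=\phi(c)$. No positivity is assumed. We call $\phi$ \emph{invertible} if all the scalar matrices $\phi(u^{[n]})$ are invertible. The 2-character $\chi_X$ of a graph is defined in Section \ref{sec:char}.

\begin{main}\label{A}
The morphisms $\chi_X\to\chi_Y$ are exactly the traces on $\cO(X,Y)$. Moreover the following are equivalent:
\begin{enumerate}
\item $X$ and $Y$ have the same homomorphism counts from toroidal graphs.
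\item The 2-characters $\chi_X$ and $\chi_Y$ are isomorphic.
\item There is an invertible trace on $\cO(X,Y)$.
\end{enumerate}
Similarly, $X$ and $Y$ have the same counts from projective-planar graphs if and only if there is an invertible symmetric functional on $\cO(X,Y)$.
\end{main}

\subsection{Criteria for every surface}

For a general surface we need one variable for each handle or cross-cap, and one more.

\begin{defn}\label{def:trace}
Let $k=a+b$. An \emph{$(a,b)$-trace} on $\cO(X,Y)$ is a multilinear form $\phi(c_0,c_1,\dots,c_k)$ which is a trace in each of $c_1,\dots,c_a$, is symmetric in each of $c_{a+1},\dots,c_k$, and satisfies
\begin{align}
\sum_{\bx_1,\dots,\bx_k}\phi(u_{\by,\,\bx_1\cdots\bx_k},\,u_{\by_1\bx_1},\dots,u_{\by_k\bx_k})&=\delta_{\by,\,\by_1\cdots\by_k},\label{o1}\\
\sum_{\by_1,\dots,\by_k}\phi(u_{\by_1\cdots\by_k,\,\bx},\,u_{\by_1\bx_1},\dots,u_{\by_k\bx_k})&=\delta_{\bx,\,\bx_1\cdots\bx_k}\label{o2}
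\end{align}
for all words of matching lengths, the empty word included.
\end{defn}

For the sphere this is just a functional with $\phi(1)=1$, and one exists precisely when $\cO(X,Y)\ne0$.

There is also a numerical criterion. A nonzero $\cO(X,Y)$ has a canonical trace $h$ for which $h(c^*c')$ is an inner product (Section \ref{sec:orth}). Let $c,c'$ run over an orthonormal basis of the span $\cO_n$ of the monomials of length $n$, and set
\begin{equation}\label{Z}
Z_n(X,Y)=h\Bigl(\Bigl(\sum_{c,c'}c\,c'c^*c'^*\Bigr)^{a}\Bigl(\sum_c c\,(c^*)^t\Bigr)^{b}\Bigr).
\end{equation}

\begin{main}\label{B}
For $\Sigma=\Sigma_{a,b}$ the following are equivalent:
\begin{enumerate}
\item $X\equiv_\Sigma Y$.
\item There is an $(a,b)$-trace on $\cO(X,Y)$.
\item $\cO(X,Y)\neq0$, and $Z_n(X,X)=Z_n(X,Y)=Z_n(Y,Y)$ for all $n$.
\end{enumerate}
If $\cO(X,X)$ is finite-dimensional, these are also equivalent to:
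\begin{enumerate}
\setcounter{enumi}{3}
\item $\cO(X,Y)\ne0$, and the number
\[
\zeta_\Sigma=\sum_\sigma \nu(\sigma)^b\,(\dim\sigma)^{2-2a-b}
\]
is the same for $\cO(X,X)$, $\cO(X,Y)$ and $\cO(Y,Y)$.
\end{enumerate}
\end{main}

Here $\sigma$ runs over the irreducible representations, $\nu(\sigma)\in\{1,0,-1\}$ is the Frobenius--Schur indicator with respect to $t$, and $0^0=1$. For the torus, (iv) asks that the three algebras have equally many irreducible representations.

\subsection{Which counts are determined}

A drawing of a graph is \emph{independently even} if any two edges without a common endpoint cross an even number of times.

\begin{main}\label{C}
Let $G$ be a connected graph such that $X\equiv_\Sigma Y$ always implies $\hom(G,X)=\hom(G,Y)$. Then $G$ has an independently even drawing on $\Sigma$. Consequently:
\begin{enumerate}
\item The disjoint unions of toroidal graphs form a homomorphism distinguishing closed class. So do the disjoint unions of projective-planar graphs.
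\item For any $\Sigma$, such a graph $G$ embeds in $\Sigma$ if its maximum degree is at most three.
\item The relation $\equiv_\Sigma$ implies $\equiv_{\Sigma'}$ if and only if every graph which embeds in $\Sigma'$ embeds in $\Sigma$.
\end{enumerate}
\end{main}

This does not settle Roberson's conjecture for every surface. We pass from drawings to embeddings by Hanani--Tutte theorems, and the strong form of that theorem fails in genus four \cite{FK}.

\subsection{Comparison with previous work}

The closest results are the planar theorems of \cite{MR} and \cite{Ro}, and the hierarchy of \cite{NS}. To our knowledge, neither a characterization of $\equiv_\Sigma$ nor closedness was known for any surface other than the sphere. Part (iii) of Theorem \ref{C} contains the hierarchy by Euler genus, and also compares orientable with non-orientable surfaces.

Several tools are borrowed. Musto, Reutter and Verdon \cite{MRV} treat finite-dimensional quantum isomorphisms as the morphisms of a 2-category. Annular diagrams come from Jones \cite{Jo}. Turning equal counts into intertwining matrices, by comparing traces or Gram matrices, is the method of Grohe, Rattan and Seppelt \cite{GRS}; see also the proof of the planar theorem in \cite{KRSZ}. Lemma \ref{lem:PW} is the known orthogonality relation for bi-Galois objects \cite{BDV,BCE}, which we reprove. The numbers $\zeta_\Sigma$ are the state sums familiar from the formulas of Frobenius, Schur and Mednykh \cite{FHK,Tu}. In Section \ref{sec:closed} we use the graphs of Cai, F\"urer and Immerman \cite{CFI} and Roberson's analysis of them \cite{Ro}.

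From \cite{Ba} we take the plan of the argument: make the character functorial, prove it fully faithful, and read off isomorphisms of characters from the morphisms between objects. Its theorems concern finite groups, and our algebras are often infinite-dimensional, so we prove what we need directly.

\subsection{Overview}

Section \ref{sec:diag} translates homomorphism counts into string diagrams. Section \ref{sec:char} defines the 2-character and proves Theorem \ref{A}. Sections \ref{sec:multi} and \ref{sec:orth} prove Theorem \ref{B}, and Section \ref{sec:closed} proves Theorem \ref{C}.

\section{String diagrams}\label{sec:diag}

In this section we set up three kinds of diagram, and show that together they express the counts from any surface.

Let $V_X=\CC^{V(X)}$, with orthonormal basis $e_x$. The vectors $e_\bx$, for words $\bx$ of length $n$, form a basis of $V_X^{\otimes n}$. We use five \emph{boxes}: the adjacency matrix $A$, the maps
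\[
m(e_x\otimes e_{x'})=\delta_{xx'}e_x,\qquad \eta(1)=\sum_xe_x,
\]
and the transposes $m^T$ and $\eta^T$. Cups and caps are $m^T\eta$ and $\eta^Tm$.

\begin{defn}
A \emph{flat diagram} $n\to n'$ is a formal composite of layers $1^{\otimes i}\otimes s\otimes 1^{\otimes j}$, where $s$ is a box. An \emph{annular diagram} may also have layers which rotate all the strands cyclically. A \emph{reversible diagram} may instead have layers which reverse the order of all the strands.
\end{defn}

A diagram $D$ gives a real matrix $D_X\colon V_X^{\otimes n}\to V_X^{\otimes n'}$. Turning $D$ upside down gives a diagram $D^T$ of the same kind, whose matrix is the transpose.

A \emph{closed network} is any collection of boxes with all their legs joined by wires. Its value on $X$ is the corresponding tensor contraction.

\begin{lem}\label{lem:dict}
\begin{enumerate}
\item The value of a closed network drawn on $\Sigma$ without crossings is either identically zero, or is $\hom(F,-)$ for a graph $F$ which embeds in $\Sigma$.
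\item Present $\Sigma$ minus an open disc as a rectangle with bands attached along its top and bottom. If $F$ embeds in $\Sigma$, then $\hom(F,-)$ is the value of a network consisting of a flat diagram in the rectangle and parallel wires along the bands.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Remove the $A$-boxes. Each remaining connected piece carries one summation index. Regard the pieces as vertices and the $A$-boxes as edges. The resulting multigraph is a minor of the network, so it embeds in $\Sigma$, and the network counts its homomorphisms. A loop makes the count zero, and parallel edges may be merged.

(ii) The graph misses a disc, so it can be drawn in the rectangle with bands. Replace each vertex by a small tree of boxes $m,m^T,\eta,\eta^T$, and put an $A$-box on each edge. Make the drawing transverse to an arc across each band, and push everything outside thin neighbourhoods of these arcs into the rectangle. After a further isotopy, a height function cuts the rectangle into layers, each with one box, cup or cap.
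\end{proof}

Fix $a$ and $b$, and put $k=a+b$. A \emph{tuple} $\bD=(D_0,\dots,D_k)$ consists of a flat diagram $D_0$, annular diagrams $D_1,\dots,D_a$, and reversible diagrams $D_{a+1},\dots,D_k$. Its source and target are sequences $\bn=(n_0,\dots,n_k)$, and we put $\bD_X=(D_0)_X\otimes\dots\otimes(D_k)_X$. Tuples are closed under composition and transposition.

Call $\bn$ \emph{balanced} if $n_0=n_1+\dots+n_k$. When both the source and the target of $\bD$ are balanced, we can form
\[
[\bD]_X=\Tr\Bigl(\bigl((D_1)_X\otimes\dots\otimes(D_k)_X\bigr)\,(D_0)_X^T\Bigr).
\]

\begin{prop}\label{prop:surf}
We have $X\equiv_{\Sigma_{a,b}}Y$ if and only if $[\bD]_X=[\bD]_Y$ for every tuple $\bD$ with balanced source and target.
\end{prop}

\begin{proof}
Draw the network $[\bD]$ on the sphere, treating $D_1,\dots,D_k$ as black boxes. An annular diagram can be drawn on a cylinder without crossings, so each of the first $a$ boxes can be replaced by a handle. In a reversible diagram, a reversal can be moved past a flat layer by taking the mirror image of that layer. This leaves at most one reversal, which can be drawn through one cross-cap. So $[\bD]$ can be drawn on $\Sigma_{a,b}$, and Lemma \ref{lem:dict}(i) gives one implication.

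For the other, let each of $D_1,\dots,D_a$ be a rotation which exchanges two blocks of strands, and let each remaining $D_i$ with $i>0$ be a reversal. Thicken each block to a band, with a half twist for each reversal. We get a rectangle, containing $D_0^T$, with $2a+b$ bands attached. The two bands of a rotation are interlaced, and bands belonging to different $D_i$ are nested.

The mod 2 intersection form of this surface is therefore the sum of $a$ hyperbolic planes and the identity form of rank $b$. It is nondegenerate, so the boundary is connected. The Euler characteristic is $1-2a-b$, and the surface is orientable exactly when $b=0$. Hence it is $\Sigma_{a,b}$ minus a disc. By Lemma \ref{lem:dict}(ii), every count from $\Sigma_{a,b}$ has the form $[\bD]$.
\end{proof}

\section{Graphs and their 2-characters}\label{sec:char}

In this section we define the 2-character of a graph, show that it is fully faithful, and prove Theorem \ref{A}. We begin with the finite group example on which this is modelled.

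\subsection{Warm-up: twisted group algebras}

A 2-cocycle $\psi$ on a finite group $\Gamma$ defines a one-dimensional 2-representation. The morphisms to it from the trivial one are the modules over the twisted group algebra $\CC_\psi[\Gamma]$, which has a basis $u_g$ indexed by $\Gamma$. Up to complex conjugation, Bartlett's functor sends a module to the function $g\mapsto\Tr(u_g)$. Full faithfulness says that the morphisms of 2-characters are all the traces on $\CC_\psi[\Gamma]$ \cite{Ba,Wi}.

The two 2-characters are thus isomorphic when some trace is nonzero on every $u_g$. This happens exactly when $u_g$ and $u_{g'}$ commute whenever $g$ and $g'$ do. Commuting pairs describe $\Gamma$-bundles on the torus, so this is a condition about the torus.

For graphs, $\cO(X,Y)$ replaces $\CC_\psi[\Gamma]$, and the matrices $u^{[n]}$ replace the elements $u_g$.

\subsection{The 2-character functor is fully faithful}

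\begin{defn}
The \emph{2-character} $\chi_X$ is the sequence of spaces $V_X^{\otimes n}$, $n\ge0$, with the action of the annular diagrams. A morphism $\chi_X\to\chi_Y$ is a family of linear maps $\Phi_n\colon V_X^{\otimes n}\to V_Y^{\otimes n}$ such that $\Phi_{n'}D_X=D_Y\Phi_n$ for each annular diagram $D\colon n\to n'$.
\end{defn}

For a functional $\phi$ on $\cO(X,Y)$, let $\chi(\phi)$ be the family $\Phi_n=\phi(u^{[n]})$. If $\phi$ is the character of a finite-dimensional quantum isomorphism, then $\Phi_n$ is that quantum isomorphism closed into a loop around $n$ strands. This is Bartlett's formula.

\begin{prop}\label{prop:ff}
The map $\phi\mapsto\chi(\phi)$ is a bijection from linear functionals on $\cO(X,Y)$ to families which intertwine all flat diagrams. Under it, traces correspond to families which intertwine all annular diagrams. Symmetric functionals correspond to families which intertwine all reversible diagrams.
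\end{prop}

\begin{proof}
The monomials $u_{\by\bx}$ are a basis of the free algebra on the $u_{yx}$. So an arbitrary family $(\Phi_n)$ is the same as a functional on the free algebra.

The five sets of relations in \eqref{rel} are the entries of the matrix equations $u^{[n']}s_X=s_Yu^{[n]}$, for $s=m,m^T,\eta,\eta^T,A$. Multiplying these on both sides by monomials gives precisely the entries of $u^{[n']}D_X-D_Yu^{[n]}$, where $D$ is a flat layer. Hence a functional kills the ideal of relations if and only if its family intertwines every flat layer.

A functional is a trace when its value on a monomial is unchanged by cyclic rotation. This says that each $\Phi_n$ commutes with rotation. In the same way, it is symmetric when each $\Phi_n$ commutes with reversal.
\end{proof}

Functionals are composed using the homomorphism $\cO(X,Z)\to\cO(Y,Z)\otimes\cO(X,Y)$ given by $u_{zx}\mapsto\sum_yu_{zy}\otimes u_{yx}$, and this multiplies the matrices $\Phi_n$. So graphs and traces form a category, and $\chi$ is a fully faithful functor on it. When $\cO(X,Y)$ is finite-dimensional it is semisimple, by Lemma \ref{lem:PW} below. The traces are then the complexified Grothendieck group of quantum isomorphisms, as in \cite{Ba}.

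\subsection{Proof of Theorem \ref{A}}

Proposition \ref{prop:ff} gives the first assertion, and the equivalence of (ii) and (iii). By Proposition \ref{prop:surf} with $(a,b)=(1,0)$, condition (i) says that
\begin{equation}\label{tr}
\Tr D_X=\Tr D_Y\quad\text{for every annular diagram }D\colon n\to n .
\end{equation}
This clearly follows from (ii).

Conversely, assume \eqref{tr} and fix $r$. Consider the pairs $(D_X,D_Y)$, where $D\colon n\to n'$ is annular and $n,n'\le r$. They span a finite-dimensional $C^*$-algebra, which is represented on $\bigoplus_{n\le r}V_X^{\otimes n}$ and on $\bigoplus_{n\le r}V_Y^{\otimes n}$. These representations have the same character, by \eqref{tr} and because diagrams with $n\neq n'$ have trace zero. So they are unitarily equivalent.

The equivalence commutes with the identity diagrams, and hence consists of unitaries $\Phi_0,\dots,\Phi_r$. Unitary groups are compact, so a diagonal subsequence as $r\to\infty$ converges to a unitary isomorphism $\chi_X\to\chi_Y$.

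For the projective plane, take $(a,b)=(0,1)$ and replace annular diagrams by reversible ones throughout. \qed

\section{Traces for a general surface}\label{sec:multi}

In this section we prove that (i) and (ii) of Theorem \ref{B} are equivalent. The previous argument used the fact that a composite of two cylinders is a cylinder. Composing pieces of higher genus raises the genus, so we now compare inner products instead of traces.

Write $V_X(\bn)=V_X^{\otimes n_0}\otimes\dots\otimes V_X^{\otimes n_k}$. For balanced $\bn$, this space contains the vector
\[
I_X(\bn)=\sum_{\bx_1,\dots,\bx_k}e_{\bx_1\cdots\bx_k}\otimes e_{\bx_1}\otimes\dots\otimes e_{\bx_k}.
\]
If $\bD\colon\bn\to\bn'$ has balanced source and target, then expanding in matrix entries gives
\begin{equation}\label{ip}
[\bD]_X=I_X(\bn')^T\,\bD_X\,I_X(\bn).
\end{equation}

\begin{lem}\label{lem:multi}
An $(a,b)$-trace on $\cO(X,Y)$ is the same thing as a family of linear maps $\Phi_\bn\colon V_X(\bn)\to V_Y(\bn)$ which intertwines all tuples and satisfies
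\[
\Phi_\bn I_X(\bn)=I_Y(\bn),\qquad \Phi_\bn^T I_Y(\bn)=I_X(\bn)
\]
for all balanced $\bn$.
\end{lem}

\begin{proof}
Let $\Phi_\bn$ have the entries $\phi(u_{\by_0\bx_0},\dots,u_{\by_k\bx_k})$. Apply Proposition \ref{prop:ff} in one variable at a time, with the other indices fixed. The two displayed equations are \eqref{o1} and \eqref{o2}.
\end{proof}

\begin{prop}\label{prop:multi}
We have $X\equiv_{\Sigma_{a,b}}Y$ if and only if there is an $(a,b)$-trace on $\cO(X,Y)$.
\end{prop}

\begin{proof}
Given $\Phi$ as in the lemma, equation \eqref{ip} gives
\[
[\bD]_X=I_X^T\bD_XI_X=I_Y^T\Phi\,\bD_XI_X=I_Y^T\bD_Y\Phi I_X=[\bD]_Y .
\]
So $X\equiv_{\Sigma_{a,b}}Y$ by Proposition \ref{prop:surf}.

Conversely, suppose that $X\equiv_{\Sigma_{a,b}}Y$. For any $\bn$, let $W_X(\bn)\subseteq V_X(\bn)$ be spanned by the vectors $\bD_XI_X$, where $\bD$ has balanced source and has target $\bn$. These vectors are real. By \eqref{ip}, the inner product of $\bD_XI_X$ and $\bD'_XI_X$ is $[\bD^T\bD']_X$, which equals $[\bD^T\bD']_Y$ by Proposition \ref{prop:surf}. Therefore
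\[
\bD_XI_X\longmapsto \bD_YI_Y
\]
is a well-defined real isometry of $W_X(\bn)$ onto $W_Y(\bn)$. Extend it by zero on the orthogonal complement, to get $\Phi_\bn$.

The maps $\Phi_\bn$ intertwine tuples on the spaces $W_X$ by construction. Tuples also preserve the complements $W_X^\perp$, since their transposes preserve $W_X$. So $\Phi$ intertwines tuples everywhere. Finally $\Phi I_X=I_Y$, and $\Phi^TI_Y=I_X$ because $\Phi^T\Phi$ is the projection onto $W_X$.
\end{proof}

Taking $a=b=0$ recovers the planar theorem: the planar counts agree if and only if $\cO(X,Y)\ne0$.

\section{Orthogonality relations}\label{sec:orth}

In this section we show that the numbers $Z_n$ are inner products of vectors attached to $X$ and $Y$. We then evaluate them in the finite-dimensional case, which completes the proof of Theorem \ref{B}. Each condition of that theorem implies $\cO(X,Y)\neq0$, so we assume this throughout. Thus closed flat diagrams have the same values on $X$ and $Y$.

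\subsection{The canonical trace}

Take the formal linear combinations of flat diagrams $0\to n$, with the hermitian form $\langle D,D'\rangle=(D^TD')_X=(D^TD')_Y$. Dividing by the null vectors gives a Hilbert space $\cH_n$, and evaluation gives isometries
\[
i_X\colon\cH_n\to V_X^{\otimes n},\qquad i_Y\colon\cH_n\to V_Y^{\otimes n}.
\]
Flat diagrams act on the spaces $\cH_n$. So do rotations, since the outermost strand of a flat diagram $0\to n$ can be led round to the other side. The maps $i_X$ and $i_Y$ intertwine these actions. So do their adjoints, because annular diagrams are closed under transposition. By Proposition \ref{prop:ff}, there is a trace $h$ on $\cO(X,Y)$ with
\begin{equation}\label{haar}
h(u^{[n]})=i_Y\,i_X^* .
\end{equation}

In the same way, the flat diagrams $n\to n$ modulo null vectors form a finite-dimensional $C^*$-algebra $P_n$. It acts faithfully on $V_X^{\otimes n}$ and on $V_Y^{\otimes n}$, with the same character. So each of these spaces is unitarily isomorphic to
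\[
\bigoplus_\alpha S_\alpha\otimes\CC^{d_\alpha},
\]
where the $S_\alpha$ are the simple $P_n$-modules and $d_\alpha\ge1$. The matrix $u^{[n]}$ intertwines the two actions. Hence it has the form $\bigoplus_\alpha1\otimes u^\alpha$, where $u^\alpha$ is a $d_\alpha\times d_\alpha$ matrix over $\cO(X,Y)$.

\begin{lem}\label{lem:PW}
The elements $\sqrt{d_\alpha}\,u^\alpha_{pq}$ form an orthonormal basis of $\cO_n$ for the form $h(c^*c')$. In particular this form is positive definite on $\cO(X,Y)$, and $\dim\cO_n=\sum_\alpha d_\alpha^2$.
\end{lem}

\begin{proof}
Write $\bar\bx$ for the reverse of the word $\bx$, so that $u_{\by\bx}^*=u_{\bar\by\bar\bx}$. Identify $\End(V_X^{\otimes n})$ with $V_X^{\otimes2n}$ by sending the matrix unit $E_{\bx\bz}$ to $e_{\bx\bar\bz}$. This is done by bending strands, so it identifies $P_n$ with $\cH_{2n}$.

Equation \eqref{haar} for $2n$ now describes the map $M\mapsto h(u^{[n]}Mu^{[n]*})$. It projects $M$ orthogonally onto $P_n$, and lets the result act on $V_Y^{\otimes n}$. This projection discards the blocks between different $\alpha$, and takes the normalized trace over each $\CC^{d_\alpha}$. Applying it to matrix units gives
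\[
h\bigl(u^\alpha_{pq}(u^\beta_{rs})^*\bigr)=\delta_{\alpha\beta}\,\delta_{pr}\,\delta_{qs}/d_\alpha .
\]
The $u^\alpha_{pq}$ span $\cO_n$ and $h$ is a trace, so the first claim follows. The spaces $\cO_n$ increase with $n$, because $\sum_xu_{yx}=1$, and their union is $\cO(X,Y)$.
\end{proof}

Let $C\in P_n$ be the central element which acts on $S_\alpha$ as the positive number $d_\alpha/\dim S_\alpha$. Then
\begin{equation}\label{cas}
\sum_c c\otimes c^*=\sum_{\by,\bx}(C_Yu^{[n]})_{\by\bx}\otimes u_{\by\bx}^*,
\end{equation}
where $c$ runs over an orthonormal basis of $\cO_n$. Indeed, neither side depends on the choice of orthonormal bases, and in the bases above both sides equal $\sum_{\alpha,p,q}d_\alpha\,u^\alpha_{pq}\otimes(u^\alpha_{pq})^*$.

Note that the same $\cH_n$, $P_n$, $d_\alpha$ and $C$ serve for the pairs $(X,X)$, $(X,Y)$ and $(Y,Y)$.

\subsection{The vector of a surface}

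Put $\ell=2n(2a+b)$, and define $w_X\in V_X^{\otimes\ell}$ by
\[
w_X=\Bigl(\sum_{\bx,\bz}e_{\bx\,\bz\,\bar\bx\,\bar\bz}\Bigr)^{\otimes a}\otimes\Bigl(\sum_{\bx}e_{\bx\,\bx}\Bigr)^{\otimes b},
\]
where the words have length $n$. This is the standard pattern of bands for $\Sigma=\Sigma_{a,b}$, with $n$ wires along each band. Let $\xi_n(X)=i_X^*w_X\in\cH_\ell$.

\begin{lem}\label{lem:xi}
If $X\equiv_\Sigma Y$, then $\xi_n(X)=\xi_n(Y)$ for all $n$. Conversely, if this equality holds for arbitrarily large $n$, then $X\equiv_\Sigma Y$.
\end{lem}

\begin{proof}
For a flat diagram $D\colon0\to\ell$ we have $\langle\xi_n(X),D\rangle=w_X^TD_X$. This is the value of the network obtained by joining up the strands of $D$ along the bands. So the first statement follows from Lemma \ref{lem:dict}(i).

For the second, apply Lemma \ref{lem:dict}(ii) to a graph on $\Sigma$, and take $n$ at least as large as the number of wires on each band. Bring every band up to exactly $n$ wires by adding wires along its edge, each ended by two $\eta$-boxes. Each added wire multiplies the value by $|V(X)|=|V(Y)|$, which is nonzero.
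\end{proof}

\begin{prop}\label{prop:gram}
There is a positive definite operator $K$ on $\cH_\ell$, the same for all three pairs, such that
\[
Z_n(X,Y)=\langle\xi_n(Y),K\xi_n(X)\rangle .
\]
Hence $Z_n(X,X)=Z_n(X,Y)=Z_n(Y,Y)$ if and only if $\xi_n(X)=\xi_n(Y)$.
\end{prop}

\begin{proof}
Put
\[
K=(C\otimes C\otimes1\otimes1)^{\otimes a}\otimes(C\otimes1)^{\otimes b}\in P_\ell ,
\]
where each $1$ stands for $n$ strands. It is positive definite on $V_X^{\otimes\ell}$, and hence on $\cH_\ell$. Substitute \eqref{cas} for every sum in \eqref{Z}, using $u_{\by\bx}^*=u_{\bar\by\bar\bx}$ and $(u_{\by\bx}^*)^t=u_{\by\bx}$. Together with \eqref{haar}, this gives
\[
Z_n(X,Y)=w_Y^T\,K_Y\,h(u^{[\ell]})\,w_X=\langle i_Y^*w_Y,K\,i_X^*w_X\rangle .
\]
Writing $\delta=\xi_n(X)-\xi_n(Y)$, we get
\[
Z_n(X,X)+Z_n(Y,Y)-2\operatorname{Re}Z_n(X,Y)=\langle\delta,K\delta\rangle,
\]
and the last statement follows.
\end{proof}

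Lemma \ref{lem:xi} and Proposition \ref{prop:gram} show that (i) and (iii) of Theorem \ref{B} are equivalent.

\subsection{Wrapping up the proof}

Suppose now that $\cO(X,X)$ has finite dimension $N$. By Lemma \ref{lem:PW}, all three algebras have dimension $N$, and each equals its subspace $\cO_n$ for large $n$. Each has a faithful positive trace, so is a direct sum of matrix $*$-algebras $M_{\dim\sigma}(\CC)$.

If $t$ moves the block of $\sigma$, then $\nu(\sigma)=0$. Otherwise $t$ acts on that block as $c\mapsto Bc^TB^{-1}$ for some matrix $B$, and $\nu(\sigma)$ is defined by $B^T=\nu(\sigma)B$.

\begin{lem}\label{lem:zeta}
For large $n$, we have $Z_n=N^{2a+b-1}\zeta_\Sigma$ for each of the three algebras.
\end{lem}

\begin{proof}
The relations \eqref{rel} give $u^{[n]}u^{[n]*}=1$. So by Lemma \ref{lem:PW}, $\sum_ccc^*=\sum_\alpha d_\alpha^2=N$. Left multiplication by an element $f$ therefore has trace $\sum_ch(c^*fc)=Nh(f)$. In other words,
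\[
h=\frac1N\sum_\sigma(\dim\sigma)\Tr_\sigma .
\]
It follows that the matrix units $E_{pq}$ of the blocks, scaled by $(N/\dim\sigma)^{1/2}$, form another orthonormal basis. Summing over the matrix units of the block of $\sigma$, we find
\[
\sum_{p,q,r,s}E_{pq}E_{rs}E_{qp}E_{sr}=1_\sigma,\qquad \sum_{p,q}E_{pq}(E_{qp})^t=\nu(\sigma)1_\sigma .
\]
For the second formula, the sum is $B^TB^{-1}$ if $t$ preserves the block, and is zero otherwise. Substituting in \eqref{Z} gives
\[
Z_n=\frac1N\sum_\sigma(\dim\sigma)^2\Bigl(\frac N{\dim\sigma}\Bigr)^{2a+b}\nu(\sigma)^b .\qedhere
\]
\end{proof}

So (iv) says that the three numbers $Z_n$ agree for all large $n$. By Lemma \ref{lem:xi} and Proposition \ref{prop:gram}, this is equivalent to (i). The proof of Theorem \ref{B} is complete.

As an application we get an effective form of Lov\'asz's theorem. A graph has \emph{no quantum symmetry} if $\cO(X,X)$ is commutative, in which case $N=|\Aut X|$. There are also graphs for which $\cO(X,X)$ is finite-dimensional and not commutative \cite{RS}.

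\begin{cor}
Suppose that $\dim\cO(X,X)=N<\infty$. If $4^g>N/|\Aut X|$, then $X$ is determined up to isomorphism by its counts from graphs of orientable genus at most $g$. A graph with no quantum symmetry is determined by its toroidal counts, and also by its projective-planar counts.
\end{cor}

\begin{proof}
Suppose that $X\equiv_\Sigma Y$ but $X\not\cong Y$. Then every irreducible representation of $\cO(X,Y)$ has dimension at least two. Since $\sum_\sigma(\dim\sigma)^2=N$, this algebra has $|\zeta_\Sigma|\le N/2^{2a+b}$. But $\cO(X,X)$ has $\zeta_\Sigma\ge|\Aut X|$ when $b=0$, and has $\zeta_\Sigma=N$ for every surface when it is commutative. In each of the stated cases this contradicts (iv).
\end{proof}

\section{From homomorphism counts to drawings}\label{sec:closed}

In this section we prove Theorem \ref{C}. We first recall the standard pair of graphs attached to $G$. Then we turn any graph on $\Sigma$ which distinguishes this pair into a drawing of $G$.

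\subsection{The untwisted and twisted graphs}

Let $G$ be connected, with at least one edge, and let $E(v)$ be the set of edges at $v$. Given $\beta\colon V(G)\to\mathbb F_2$, the graph $G_\beta$ has as vertices the pairs $(v,s)$, where $s\in\mathbb F_2^{E(v)}$ and $\sum_es_e=\beta(v)$. The vertices $(v,s)$ and $(w,s')$ are adjacent when $vw$ is an edge and $s_{vw}=s'_{vw}$.

Let $X=G_0$, and let $Y=G_\beta$, where $\beta$ is nonzero at a single vertex $v_0$. The next lemma is Roberson's oddomorphism criterion \cite{Ro}, stated in terms of chains. All chains have coefficients in $\mathbb F_2$.

\begin{lem}\label{lem:odd}
We have $\hom(F,Y)\le\hom(F,X)$ for every $F$, with strict inequality for $F=G$. Whenever the inequality is strict, there are
\begin{itemize}
\item a homomorphism $f\colon F\to G$,
\item for each vertex $v$ of $G$, a set $O_v\subseteq f^{-1}(v)$ of odd size, and
\item for each edge $e=vw$ of $G$, a set $R_e$ of edges of $F$ lying over $e$, with $\partial R_e=O_v+O_w$.
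\end{itemize}
\end{lem}

\begin{proof}
The lifts of a given $f\colon F\to G$ to $G_\beta$ are the solutions of a linear system. It has an unknown $s_{p,e}$ for each $p\in V(F)$ and $e\in E(f(p))$, and one equation for each vertex and each edge of $F$. The system for $X$ is the homogeneous version of the system for $Y$. This gives the inequality, which is strict exactly when the system for $Y$ is inconsistent for some $f$. For the identity map of $G$, the sum of all the equations is $0=1$.

In an inconsistent system, the equations of some set $O$ of vertices and some set $R$ of edges add up to $0=1$. Let $O_v$ and $R_e$ be the parts lying over $v$ and $e$. The vanishing of the coefficients of the $s_{p,e}$ says that $\partial R_e=O_v+O_w$. The constant term says that $|O_{v_0}|$ is odd. A boundary has even size and $G$ is connected, so every $|O_v|$ is odd.
\end{proof}

\subsection{Constructing the drawing}

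\begin{prop}\label{prop:draw}
If $X\not\equiv_\Sigma Y$ for this pair, then $G$ has an independently even drawing on $\Sigma$.
\end{prop}

\begin{proof}
Take a graph $F\subset\Sigma$ which distinguishes the pair, and the data of Lemma \ref{lem:odd}. Choose distinct points $p_v\in\Sigma\setminus F$ for $v\in V(G)$. Let $T_v$ be a sum of arcs from $p_v$, one to each point of $O_v$, with all arcs in general position. Since $|O_v|$ is odd, $\partial T_v=O_v+p_v$. So for each edge $e=vw$, the chain
\[
\gamma_e=R_e+T_v+T_w
\]
has boundary $p_v+p_w$.

Write a dot for the number of crossings mod 2. Order the vertices of $G$, and for a vertex $x$ not on $e$ put
\[
\lambda(e,x)=R_e\cdot T_x+\sum_{v\in e,\ v<x}T_v\cdot T_x .
\]
Suppose that $e$ and $e'$ have no common endpoint. Then $R_e$ and $R_{e'}$ are disjoint subgraphs of $F$, so they do not meet. Expanding the remaining terms gives
\[
\gamma_e\cdot\gamma_{e'}=\sum_{x\in e'}\lambda(e,x)+\sum_{v\in e}\lambda(e',v).
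\]

Now add to $\gamma_e$ a small circle around $p_x$ whenever $\lambda(e,x)=1$, keeping all these circles disjoint. Such a circle crosses the $|O_x|$ arcs of $T_x$ and nothing else. So it changes $\gamma_e\cdot\gamma_{e'}$ exactly when $x\in e'$. After these additions, $\gamma_e\cdot\gamma_{e'}=0$ for all edges $e,e'$ without a common endpoint.

It remains to make each $\gamma_e$ into an arc. It consists of a path from $p_v$ to $p_w$ and some closed curves. Perturb these into general position, keeping the ends of the path fixed. Join each closed curve to the path along a thin band which avoids the points $p_x$; the two sides of a band cross other curves in pairs. Finally, smooth each self-crossing in the way that keeps the arc connected. None of these steps changes the parity of the crossings between edges without a common endpoint.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

We use two published theorems.
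\begin{itemize}
\item \emph{Strong Hanani--Tutte.} A graph with an independently even drawing on the projective plane \cite{PSSt}, or on the torus \cite{FPS}, embeds in that surface.
\item \emph{Weak Hanani--Tutte.} If a graph has a drawing on a closed surface in which every two edges cross an even number of times, then it embeds in that surface \cite{CN,PSS}.
\end{itemize}

Let $G$ be as in the theorem; we may assume that it has an edge. It distinguishes the pair $X,Y$ above, by Lemma \ref{lem:odd}. So $X\not\equiv_\Sigma Y$, and Proposition \ref{prop:draw} gives the drawing.

(i) Let $\Sigma$ be the torus or the projective plane, and let $H$ be a graph with a component $G$ which does not embed in $\Sigma$. By the strong Hanani--Tutte theorem and Proposition \ref{prop:draw}, the pair attached to $G$ satisfies $X\equiv_\Sigma Y$. Counts from a connected graph are additive in the target, and counts are multiplicative over the components of the source. So $X\sqcup H$ and $Y\sqcup H$ have the same counts from all disjoint unions of graphs on $\Sigma$.

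Every component $H'$ of $H$ satisfies
\[
0<\hom(H',Y\sqcup H)\le\hom(H',X\sqcup H),
\]
and the second inequality is strict for $H'=G$. Hence $H$ distinguishes these two graphs.

(ii) At a vertex of degree at most three, any two edges are consecutive in the cyclic order. Exchanging their ends changes the parity of their crossings, and of no other pair. So we can make every two edges cross an even number of times, and the weak Hanani--Tutte theorem applies.

(iii) One direction is immediate. For the other, suppose that $F$ embeds in $\Sigma'$ but not in $\Sigma$. Working in $\Sigma'$, add edges to make $F$ connected, and replace each vertex of degree more than three by a small tree of vertices of degree three. The result $G$ embeds in $\Sigma'$. It has $F$ as a minor, so it does not embed in $\Sigma$. By (ii), it distinguishes some pair of graphs with $X\equiv_\Sigma Y$. For this pair $X\not\equiv_{\Sigma'}Y$. \qed

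\begin{thebibliography}{99}
\small

\bibitem{AMR} A. Atserias, L. Man\v{c}inska, D. E. Roberson, R. \v{S}\'amal, S. Severini and A. Varvitsiotis, Quantum and non-signalling graph isomorphisms, J. Combin. Theory Ser. B 136 (2019).

\bibitem{Ba} B. Bartlett, \emph{On unitary 2-representations of finite groups and topological quantum field theory}, PhD thesis, University of Sheffield (2008). Available as arXiv:0901.3975.

\bibitem{BDV} J. Bichon, A. De Rijdt and S. Vaes, Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups, Comm. Math. Phys. 262 (2006).

\bibitem{BCE} M. Brannan, A. Chirvasitu, K. Eifler, S. Harris, V. Paulsen, X. Su and M. Wasilewski, Bigalois extensions and the graph isomorphism game, Comm. Math. Phys. 375 (2020).

\bibitem{CFI} J.-Y. Cai, M. F\"urer and N. Immerman, An optimal lower bound on the number of variables for graph identification, Combinatorica 12 (1992).

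\bibitem{CN} G. Cairns and Y. Nikolayevsky, Bounds for generalized thrackles, Discrete Comput. Geom. 23 (2000).

\bibitem{FHK} M. Fukuma, S. Hosono and H. Kawai, Lattice topological field theory in two dimensions, Comm. Math. Phys. 161 (1994).

\bibitem{FK} R. Fulek and J. Kyn\v{c}l, Counterexample to an extension of the Hanani--Tutte theorem on the surface of genus 4, Combinatorica 39 (2019).

\bibitem{FPS} R. Fulek, M. J. Pelsmajer and M. Schaefer, Strong Hanani--Tutte for the torus, Proceedings of SoCG 2021.

\bibitem{GK} N. Ganter and M. Kapranov, Representation and character theory in 2-categories, Adv. Math. 217 (2008).

\bibitem{GRS} M. Grohe, G. Rattan and T. Seppelt, Homomorphism tensors and linear equations, Proceedings of ICALP 2022.

\bibitem{Jo} V. F. R. Jones, The annular structure of subfactors, Monogr. Enseign. Math. 38 (2001).

\bibitem{KRSZ} P. N. Kar, D. E. Roberson, T. Seppelt and P. Zeman, NPA hierarchy for quantum isomorphism and homomorphism indistinguishability, Proceedings of ICALP 2025.

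\bibitem{Kr} A. Kristj\'ansson, Counterexamples to the strong Roberson conjecture, preprint (2026).

\bibitem{Lo} L. Lov\'asz, Operations with structures, Acta Math. Acad. Sci. Hungar. 18 (1967).

\bibitem{MR} L. Man\v{c}inska and D. E. Roberson, Quantum isomorphism is equivalent to equality of homomorphism counts from planar graphs, Proceedings of FOCS 2020. Also available as arXiv:1910.06958.

\bibitem{MRV} B. Musto, D. Reutter and D. Verdon, The Morita theory of quantum graph isomorphisms, Comm. Math. Phys. 365 (2019).

\bibitem{NS} D. Neuen and T. Seppelt, Distinguishing graphs by counting homomorphisms from sparse graphs, Proceedings of LICS 2026. Also available as arXiv:2601.18602.

\bibitem{PSSt} M. J. Pelsmajer, M. Schaefer and D. Stasi, Strong Hanani--Tutte on the projective plane, SIAM J. Discrete Math. 23 (2009).

\bibitem{PSS} M. J. Pelsmajer, M. Schaefer and D. \v{S}tefankovi\v{c}, Removing even crossings on surfaces, European J. Combin. 30 (2009).

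\bibitem{Ro} D. E. Roberson, Oddomorphisms and homomorphism indistinguishability over graphs of bounded degree. Available as arXiv:2206.10321.

\bibitem{RS} D. E. Roberson and S. Schmidt, Solution group representations as quantum symmetries of graphs, J. London Math. Soc. 106 (2022).

\bibitem{Tu} V. Turaev, Dijkgraaf--Witten invariants of surfaces and projective representations of groups, J. Geom. Phys. 57 (2007).

\bibitem{Wi} S. Willerton, The twisted Drinfeld double of a finite group via gerbes and finite groupoids, Algebr. Geom. Topol. 8 (2008).

\end{thebibliography}
\end{document}
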